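\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\pdeg}{\operatorname{pdeg}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Cube}{\operatorname{Cube}}
\newcommand{\OR}{\mathrm{OR}}
\newcommand{\AND}{\mathrm{AND}}
\newcommand{\Hil}{\mathrm{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bP}{\mathbf{P}}

\title{Approximating Constant-Depth Circuits by Real Polynomials:\\ the Exponent is $2D-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the exponent in the probabilistic degree of $\mathrm{AC}^0$ over fields of characteristic zero. Circuits of size $s$ and fixed depth $D$ are known to have $\eps$-error probabilistic polynomials of degree $O((\log s)^{2D-1}\log(1/\eps))$, by a construction that goes back to Beigel, Reingold and Spielman (1991) and Tarui (1993). Over $\mathbb F_2$ the exponent $D-1$ suffices. We show that in characteristic zero the exponent $2D-1$ is optimal for every $D$: a read-once formula attains the upper bound up to a factor $O((\log\log s)^{D-1})$.

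Our tools are the finite-degree Zariski closure and the affine Hilbert function. From an inequality for Hilbert functions we deduce that a closed set which contains almost all points also contains almost all random subcubes. This leads to a lifting theorem, by which each additional layer of gates multiplies the probabilistic degree by nearly $\log^2 s$.
\end{abstract}

\tableofcontents

\section{Introduction and overview}\label{sec:intro}

\paragraph*{Notations.} We write $[n]=\{1,\ldots,n\}$, and $\log$ has base $2$. Points of $\{0,1\}^n$ are identified with subsets of $[n]$, and $\oplus$ is symmetric difference. A \textsf{$p$-random} subset contains each element independently with probability $p$; its law is $\mu_p$. The \textsf{support} $\supp P$ of a polynomial is the set of points of its domain at which it is nonzero. For Boolean functions $F$ and $G$, the composition $F\circ G$ applies $F$ to copies of $G$ on disjoint sets of variables.

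\medskip
Fix a field of characteristic zero. An \textsf{$\eps$-error probabilistic polynomial} for $F:\{0,1\}^n\to\{0,1\}$ is a finitely supported random polynomial $\bP$ such that
\[
\Pr[\bP(x)\ne F(x)]\le\eps\qquad\text{for every }x\in\{0,1\}^n.
\]
Its degree is the largest degree of a polynomial that it can take. The least possible degree is the \textsf{probabilistic degree} $\pdeg_\eps(F)$.

\subsection{Our approximation problem}

Consider circuits of AND and OR gates of unbounded fan-in, with literals as inputs. The size of a circuit counts its gates and input literals. Let $\pdeg_\eps(s,D)$ be the largest value of $\pdeg_\eps(F)$ over functions computed in size at most $s$ and depth at most $D$.

The polynomials of Beigel, Reingold and Spielman~\cite{BRS} and Tarui~\cite{Tar} spend a factor $\log s$ in degree on the output gate, and a factor $\log^2s$ on each other layer. They are a basic tool in circuit complexity, used for example in~\cite{ABFR} and in Braverman's theorem that polylogarithmic independence fools $\mathrm{AC}^0$~\cite{Bra}. Over $\mathbb F_2$, degree $O(\log s)^{D-1}\log(1/\eps)$ is enough~\cite{KS}. So lower-bound arguments that work over every field cannot give an exponent above $D-1$, and for $D\ge2$ we know of no larger exponent in the literature. We show that the true exponent is $2D-1$.

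\begin{theorem}[Probabilistic degree of $\mathrm{AC}^0$]\label{thm:main}
For every $D\ge1$ there are $c_D,C_D>0$ such that, for all large $s$ and all $\exp(-s^{1/(8D)})\le\eps\le1/3$,
\[
c_D\,\frac{(\log s)^{2D-1}}{(\log\log s)^{D-1}}\,\log\frac1\eps
\ \le\ \pdeg_\eps(s,D)\ \le\
C_D\,(\log s)^{2D-1}\log\frac1\eps .
\]
\end{theorem}

The lower bound is the new part. For example, DNFs of size $s$ can require degree $(\log s)^{3-o(1)}$ at constant error. Theorem~\ref{thm:tree} gives an explicit formula and allows the depth to grow. We do not determine the remaining factor $(\log\log s)^{D-1}$.

\subsection{Adding one layer at a time}

The main step is a lifting theorem that holds for every outer function.

\begin{theorem}[Lifting]\label{thm:lift}
Let $n\ge2^{16}$, $L=\log n$, and $L\le\Gamma\le n^{1/4}$. Put
\[
N=\Big\lfloor\frac L4\Big\rfloor\Big\lfloor\frac{L}{4\log\Gamma}\Big\rfloor .
\]
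Let $G$ be $\OR_n\circ\AND_n$ or $\AND_n\circ\OR_n$, and let $F:\{0,1\}^M\to\{0,1\}$. If $\pdeg_\eps(F\circ G)\le d$, then
\[
\pdeg_{\eps'}(F)\le\frac dN,\qquad\text{where}\quad
\eps'=\big(\eps+Mn\,e^{-\sqrt n}\big)\exp\big(64\,d\,(L/\Gamma)^{1/3}\big).
\]
\end{theorem}

The top gate of $G$ can be merged with a bottom gate of $F$ of the same type. Thus one more layer multiplies the degree by $N$, which has order $L^2/\log L$ when $\Gamma$ is a fixed power of $L$. The induction starts from a single gate, for which we determine the joint dependence on fan-in and error.

\begin{theorem}[One gate, every error]\label{thm:or}
For all $n\ge1$ and $0<\eps\le3/8$, with $k=\ln(1/\eps)$ and absolute implied constants,
\[
\pdeg_\eps(\OR_n)=\Theta\big(k\log(1+n/k)\big).
\]
\end{theorem}

The upper bound here is due to Bhandari, Harsha, Molli and Srinivasan~\cite{BHMS}. They asked whether the dependence on $n$ and $\eps$ is additive or multiplicative. They noted that an additive bound could potentially bring the exponent in Braverman's theorem down to $D+O(1)$. By Theorem~\ref{thm:main}, no construction of real probabilistic polynomials for $\mathrm{AC}^0$ has such an exponent, whether or not it proceeds gate by gate.

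\subsection{Finite-degree closure and random subcubes}

The \textsf{degree-$d$ closure} of $Z\subseteq\{0,1\}^n$ consists of the points of the cube at which every polynomial of degree at most $d$ that vanishes on $Z$ also vanishes. We call $Z$ \textsf{$d$-closed} if it equals this closure. Put $\Cube(x,S)=\{x\oplus T:T\subseteq S\}$. Both of the preceding theorems rest on the following property of closed sets.

\begin{theorem}[Subcube closure]\label{thm:cube}
Let $Z\subseteq\{0,1\}^n$ be $d$-closed and let $0<\theta\le1$. If $x$ is uniform and $S$ is an independent $\theta$-random subset of $[n]$, then
\[
\Pr[\Cube(x,S)\not\subseteq Z]\le\exp\big(32\,d\,\theta^{1/3}\big)\Pr[x\notin Z].
\]
\end{theorem}

\subsection{Affine Hilbert functions as the tool}

We follow the method of Venkitesh~\cite{Ven}. He turns a minimum-degree problem into a question about finite-degree closure, and answers that question with affine Hilbert functions, computed from block triangular evaluation matrices. His sets are unions of full layers, and their Hilbert functions have exact formulas. Our sets are the zero sets of unknown polynomials. In place of a formula we use one inequality for their Hilbert functions, summed over all degrees.

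Let $g_1,\ldots,g_m$ be a list of polynomials. Its \textsf{cells} are the sets
\[
Y_j=\{x\in\{0,1\}^n:g_1(x)=\cdots=g_{j-1}(x)=0,\ g_j(x)\ne0\},\qquad j\in[m].
\]
The inequality, Proposition~\ref{prop:hilbert}, concerns these cells and has the following consequence.

\begin{theorem}[Stability of cells]\label{thm:stab}
Let $g_1,\ldots,g_m$ have degree at most $d$, and suppose that the union $W$ of their cells is nonempty. Let $0<\delta\le1/4$. If $x$ is uniform in $W$ and $\eta$ is an independent $\delta$-random subset of $[n]$, then
\[
\Pr[\,x\text{ and }x\oplus\eta\text{ lie in the same cell}\,]\ge\exp\big(-28\,d\sqrt\delta\big).
\]
\end{theorem}

The bound does not depend on $n$, on $m$, or on the density of $W$.

\subsection{How the lower bound is proved}

There are two obstacles. The first is that exact degree arguments use too many points. The origin of an $N$-dimensional cube lies in the degree-$(N-1)$ closure of the other $2^N-1$ points. For $N$ close to $\log^2n$, a union bound over these points costs far more than a gate of fan-in $n$ can absorb. We embed the small cube so that its nonzero points are covered by about $n^{1/4}$ random subcubes. By Theorem~\ref{thm:cube}, each subcube costs essentially as much as one point.

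The second obstacle is that the error may be exponentially small, so additive estimates are of no use. Theorems~\ref{thm:cube} and~\ref{thm:stab} are multiplicative. We obtain this form from a determinant whose order of vanishing at zero is bounded by a Hilbert function, and whose size on the unit circle is bounded by noise stability. In summary,
\[
\begin{aligned}
\text{affine Hilbert functions}&\longrightarrow\text{stability of cells}\longrightarrow\text{subcube closure}\\
&\longrightarrow\text{one gate and lifting}\longrightarrow\text{circuits}.
\end{aligned}
\]

\subsection{Related work}

\paragraph*{Probabilistic degree.} The linear dependence on $\log(1/\eps)$ in the upper bound is due to Harsha and Srinivasan~\cite{HS}. They also proved $\pdeg_{1/3}(\OR_n)\ge(\log n)^{1/2-o(1)}$, improving on Meka, Nguyen and Vu~\cite{MNV}. From these works we take the use of the measures $\mu_{2^{-j}}$ and of the fall in degree under random restrictions. For polynomials $P$ such that $1-P$ is a product of affine forms, the lower bound of Theorem~\ref{thm:or} was proved up to a polylogarithmic factor in~\cite{BHMS}, extending~\cite{ABLP}. Degree lower bounds for $\mathrm{AC}^0$ with exponent $D-1$ come from the coin problem; see~\cite{LSSTV}.

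\paragraph*{Hilbert functions and sensitivity.} Hilbert functions were applied to approximation by Smolensky~\cite{Smo}, and to finite-degree closure by Nie and Wang~\cite{NW}. The results closest to Theorem~\ref{thm:stab} are the bound $8d\sqrt n$ on the average sensitivity of polynomial threshold functions~\cite{OAI}, and the influence bound for rational functions and supports of polynomials in~\cite{Gre}. The idea that the degree filtration controls sensitivity comes from those works. Such bounds give additive estimates of order $d\sqrt\delta$ for noise sensitivity, which say nothing once $\delta>d^{-2}$. We need that range, and lists of arbitrary length, so we give a separate proof.

\paragraph*{Other borrowed techniques.} Proposition~\ref{prop:reduce} is an instance of dual block composition~\cite{SZ,She}. The planting argument in Section~\ref{sec:cube} is modelled on the second moment proof of the spread lemma~\cite{MNSZ}. Lemma~\ref{lem:hit} is McDiarmid's replacement argument~\cite{McD}. The embedding in Section~\ref{sec:lift} is a random projection in the sense of~\cite{HRST}.

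\paragraph*{Organization of the paper.} Section~\ref{sec:prelim} reduces lifting to a vanishing question. Sections~\ref{sec:hilbert} and~\ref{sec:stab} prove the Hilbert function inequality and the stability theorem. Section~\ref{sec:cube} proves subcube closure. Section~\ref{sec:or} treats a single gate, and Section~\ref{sec:lift} proves the lifting theorem. Section~\ref{sec:solve} combines the two, and Section~\ref{sec:remarks} discusses the limits of the result.

\section{Preliminaries and the approximation-to-closure reduction}\label{sec:prelim}

Each statement below involves finitely many polynomials. Their coefficients generate a field that embeds in $\C$, so we prove all lower bounds over $\C$. Polynomials on a Boolean cube are taken to be multilinear, which does not increase their degree.

\subsubsection*{Polynomial functions and closed sets}

\begin{fact}\label{fact:basic}
\begin{enumerate}
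\item[\rm(a)] If $\deg P<n$, then $\sum_{x\in\{0,1\}^n}(-1)^{|x|}P(x)=0$.
\item[\rm(b)] A nonzero multilinear polynomial of degree at most $d$ is nonzero at some point of weight at most $d$, and on at least a $2^{-d}$ fraction of the cube.
\item[\rm(c)] On a finite domain, a union of supports of polynomials of degree at most $d$ is the support of a single polynomial of degree at most $d$.
\end{enumerate}
\end{fact}

These facts are standard. Check (a) on monomials. For (b), use an inclusion-minimal and an inclusion-maximal monomial, respectively. For (c), take a generic linear combination. By (c), the $d$-closed sets are exactly the zero sets of single polynomials of degree at most $d$.

\subsubsection*{Known upper bounds}

\begin{theorem}\label{thm:known}
For $0<\eps\le3/8$ and $k=\ln(1/\eps)$, the following hold with absolute constants.
\begin{enumerate}
\item[\rm(a)] {\rm\cite{BRS,Tar,BHMS}} $\pdeg_\eps(\OR_n)=\pdeg_\eps(\AND_n)=O(k\log(1+n/k))$.
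\item[\rm(b)] {\rm\cite{HS}} $\pdeg_\eps(F)\le O(k)\cdot\pdeg_{1/3}(F)$ for every Boolean function $F$.
\end{enumerate}
\end{theorem}

In~\cite{BHMS}, the bound in (a) is written in the equivalent form $O\big(\log\binom{n}{\le\log(1/\eps)}\big)$. We use Theorem~\ref{thm:known} only for upper bounds.

\subsubsection*{From exact values to a smaller degree}

Let $N\ge1$. For $u\in\{0,1\}^M$, define the box
\[
B_u=\big\{(w_1,\ldots,w_M)\in(\{0,1\}^N)^M:\ w_i=0\text{ if and only if }u_i=1\big\}.
\]
The origin of $\{0,1\}^N$ lies in the degree-$(N-1)$ closure of the nonzero layers~\cite{AF,Ven}. The next proposition is the tensor form of this fact.

\begin{proposition}[Degree reduction]\label{prop:reduce}
Let $Q$ have degree at most $d$ on $(\{0,1\}^N)^M$. There is a polynomial $Q^\flat$ of degree at most $d/N$ on $\{0,1\}^M$ such that, whenever $Q$ is constant on $B_u$, that constant equals $Q^\flat(u)$.
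\end{proposition}

\begin{proof}
For a function $h$ on $\{0,1\}^N$ and $a\in\{0,1\}$, put
\[
\chi(h)=\sum_w(-1)^{|w|}h(w),\qquad \psi_a(h)=h(0)-(1-a)\chi(h).
\]
The functional $\psi_1$ uses only the value at $0$, and $\psi_0$ uses only values at nonzero points. Both send the constant function $1$ to $1$. Hence $Q^\flat(u)=(\psi_{u_1}\otimes\cdots\otimes\psi_{u_M})(Q)$ has the required values.

Expand $Q^\flat$ in the products $\prod_{i\in I}(1-u_i)$. The coefficient indexed by $I$ is obtained, up to sign, by applying $\chi$ in each group $i\in I$ and evaluating the other groups at $0$. By Fact~\ref{fact:basic}(a), it vanishes unless some monomial of $Q$ contains all $N$ variables of each group in $I$. This requires $N|I|\le d$.
\end{proof}

To prove Theorem~\ref{thm:lift}, it is therefore enough to find a random substitution $\Pi$ such that, for each $u$, the closed set $\{\bP=F(u)\}$ is likely to contain all of $\Pi(B_u)$. The next three sections provide the tool for this.

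\section{Affine Hilbert functions of cells}\label{sec:hilbert}

For $Y\subseteq\{0,1\}^n$, the \textsf{affine Hilbert function} $\Hil_e(Y)$ is the dimension of the space of functions on $Y$ represented by polynomials of degree at most $e$. Put
\[
\sigma(Y)=\sum_{e\ge0}\big(|Y|-\Hil_e(Y)\big),\qquad \tau(Y)=\frac{n|Y|}2-\sigma(Y).
\]
A \textsf{basis on $Y$} is a family of polynomials whose restrictions form a basis of $\C^Y$. At least $|Y|-\Hil_e(Y)$ of its members have degree greater than $e$. Equality holds for all $e$ if the basis is built in order of increasing degree. Thus $\sigma(Y)$ is the least sum of degrees of a basis on $Y$.

\begin{proposition}[Hilbert function inequality]\label{prop:hilbert}
Let $Y_1,\ldots,Y_m$ be the cells of a list $g_1,\ldots,g_m$ of polynomials of degree at most $d$, and let $W$ be their union. Then
\[
\tau(W)+\sum_{j=1}^m\tau(Y_j)\le d\,|W|.
\]
\end{proposition}

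\begin{proof}
For each $j$, take a basis on $Y_j$ with degree sum $\sigma(Y_j)$, and multiply its members by $g_j$. The products still form a basis on $Y_j$. They vanish outside $W$, and on $Y_i$ for $i>j$. Let $f_1,\ldots,f_{|W|}$ be all these products. Their evaluation matrix on $W$ is block triangular with invertible diagonal blocks, so they form a basis of the functions supported in $W$. Also
\[
\sum_a\deg f_a\le d|W|+\sum_j\sigma(Y_j).
\]

Let $h_1,\ldots,h_{|W|}$ be a basis on $W$ with degree sum $\sigma(W)$. The matrix with entries
\[
\sum_{x\in\{0,1\}^n}(-1)^{|x|}f_a(x)h_b(x)=\sum_{x\in W}(-1)^{|x|}f_a(x)h_b(x)
\]
is a product of three invertible matrices. Some term of its determinant is therefore nonzero, and after reordering the $h_b$ we may assume that all diagonal entries are nonzero. Fact~\ref{fact:basic}(a) then gives $\deg f_a+\deg h_a\ge n$ for every $a$. Summing,
\[
d|W|+\sum_j\sigma(Y_j)+\sigma(W)\ge n|W|.
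\]
Since $\sum_j|Y_j|=|W|$, this is the stated inequality.
\end{proof}

\section{Determinant transfer and the stability theorem}\label{sec:stab}

We now convert this dimension count into a probability. For $I\subseteq[n]$, let $\chi_I(x)=(-1)^{|I\cap x|}$, a polynomial of degree $|I|$. For $z\in\C$, define a matrix indexed by the cube:
\begin{equation}\label{eq:kernel}
K_z(x,y)=2^{-n}\sum_{I\subseteq[n]}z^{|I|}\chi_I(x)\chi_I(y)
=\Big(\frac{1+z}2\Big)^{n-|x\oplus y|}\Big(\frac{1-z}2\Big)^{|x\oplus y|}.
\end{equation}
Then $K_1$ is the identity, and $K_{1-2\delta}$ is the transition matrix of $x\mapsto x\oplus\eta$ for $\delta$-random $\eta$. The product formula also gives
\begin{equation}\label{eq:square}
|K_{e^{it}}(x,y)|^2=K_{\cos t}(x,y)\qquad(t\in\mathbb R).
\end{equation}
Write $K_z[Y]$ for the principal submatrix on $Y$.

\begin{lemma}[Determinant transfer]\label{lem:det}
Let $Y\ne\varnothing$. Then $\tau(Y)\ge0$, the function $\Delta_Y(z)=z^{-\sigma(Y)}\det K_z[Y]$ is a polynomial, and $\Delta_Y(r)\ge r^{\tau(Y)}$ for $0<r<1$.
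\end{lemma}

\begin{proof}
By the Cauchy--Binet formula,
\[
\det K_z[Y]=2^{-n|Y|}\sum_{\mathcal I}\Big(\det\big(\chi_I(x)\big)_{x\in Y,\,I\in\mathcal I}\Big)^2z^{\sum_{I\in\mathcal I}|I|},
\]
where $\mathcal I$ ranges over families of $|Y|$ subsets of $[n]$. The coefficients are nonnegative, and their sum is $\det K_1[Y]=1$. So $\det K_z[Y]=\E z^X$ for an integer-valued random variable $X$.

A family with a nonzero term is a basis on $Y$. Hence $X\ge\sigma(Y)$, and $\Delta_Y$ is a polynomial. Complementing every member of $\mathcal I$ multiplies row $x$ by $(-1)^{|x|}$, which preserves the squared determinant. Hence $X$ and $n|Y|-X$ have the same law, and $\tau(Y)=\E X-\sigma(Y)\ge0$. Jensen's inequality gives $\Delta_Y(r)=\E r^{X-\sigma(Y)}\ge r^{\tau(Y)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Discard empty cells, and put
\[
\Stab(\rho)=\frac1{|W|}\sum_j\sum_{x,y\in Y_j}K_\rho(x,y),\qquad \Delta(z)=\prod_j\Delta_{Y_j}(z).
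\]
The probability in the theorem is $\Stab(1-2\delta)$. By~\eqref{eq:kernel}, $\Stab$ is a polynomial with nonnegative coefficients, and $\Stab(1)=1$. Proposition~\ref{prop:hilbert} and Lemma~\ref{lem:det} give
\begin{equation}\label{eq:inside}
\Delta(r)\ge r^{d|W|}\qquad(0<r<1).
\end{equation}
Apply the arithmetic-geometric mean inequality to the squared singular values of the block diagonal matrix with blocks $K_{e^{it}}[Y_j]$. Together with~\eqref{eq:square}, this gives
\begin{equation}\label{eq:circle}
|\Delta(e^{it})|^{2/|W|}\le\Stab(\cos t)\le\Stab(|\cos t|)\le1.
\end{equation}

Choose $t_0\in(0,\pi/3]$ with $\cos t_0=1-2\delta$, and set
\[
v=\tan\frac{t_0}2=\sqrt{\frac\delta{1-\delta}}\le\frac1{\sqrt3},\qquad r=\frac{1-v}{1+v}.
\]
Let $\omega$ be the Poisson measure of the point $r$, with density $(1-r^2)/(2\pi|e^{it}-r|^2)$ on $[-\pi,\pi]$. It satisfies $\omega([-\varphi,\varphi])=\frac2\pi\arctan\big(v^{-1}\tan(\varphi/2)\big)$. So the set $A=\{t:t_0\le|t|\le\pi-t_0\}$ has
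\[
\omega(A)=\frac2\pi\arctan(v^{-2})-\frac12\ge\frac2\pi\arctan3-\frac12\ge\frac14 .
\]
On $A$ we have $|\cos t|\le1-2\delta$. Since $\ln|\Delta|$ is subharmonic, \eqref{eq:inside} and~\eqref{eq:circle} yield
\[
d|W|\ln r\le\ln\Delta(r)\le\int\ln|\Delta(e^{it})|\,d\omega(t)\le\frac{|W|}{8}\ln\Stab(1-2\delta).
\]
Finally, $\ln(1/r)\le2v/(1-v^2)\le3v\le2\sqrt{3\delta}$, and $16\sqrt3<28$.
\end{proof}

\section{Closure along random subcubes}\label{sec:cube}

If a subcube leaves a closed set, then a short move within it leaves the set. By stability, the same move works from many nearby points. A second moment estimate shows that the points reached in this way are spread out.

\subsection{The uniform measure}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Let $Z$ be the zero set of $P$, where $\deg P\le d$. Call $(x,S)$ \emph{good} if $\Cube(x,S)\not\subseteq Z$. Let $\gamma$ be the probability of this event; we may assume $\gamma>0$.

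For each $S$, list the polynomials $x\mapsto P(x\oplus T)$, for $T\subseteq S$ and $|T|\le d$, in a fixed order. They have degree at most $d$. By Fact~\ref{fact:basic}(b), applied to $T\mapsto P(x\oplus T)$, the pair $(x,S)$ is good exactly when $x$ lies in a cell of this list. Let $T(x,S)$ index that cell.

Put $\delta=\theta^{2/3}/4$, and let $\eta$ be $\delta$-random. If $x\oplus\eta$ lies in the cell of $x$, then $P(x\oplus\eta\oplus T(x,S))\ne0$. Applying Theorem~\ref{thm:stab} for each $S$ and averaging, we get
\begin{equation}\label{eq:planted}
\gamma\,e^{-28d\sqrt\delta}\le\Pr\big[(x,S)\text{ is good and }x\oplus\eta\oplus T(x,S)\notin Z\big].
\end{equation}

For fixed $T$, the density of $\eta\oplus T$ with respect to $\mu_\delta$ is
\[
\Lambda_T(\xi)=\prod_{i\in T}\Big(\frac{1-\delta}{\delta}\Big)^{2\xi_i-1}.
\]
Under $\mu_\delta$ the factors are independent. Each has mean $1$ and second moment $(1-\delta)^2/\delta+\delta^2/(1-\delta)\le1/\delta$. Thus $\E\,\Lambda_T\Lambda_{T'}\le\delta^{-|T\cap T'|}$. Define
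\[
f(x,\xi)=\E_S\big[\mathbf 1_{(x,S)\text{ good}}\,\Lambda_{T(x,S)}(\xi)\big],
\]
where $\xi\sim\mu_\delta$. Expand $f^2$ using an independent copy $S'$ of $S$. Since $T(x,S')\subseteq S'$ and $|T(x,S)|\le d$,
\[
\E f^2\le\E_{x,S}\Big[\mathbf 1_{(x,S)\text{ good}}\ \E_{S'}\,\delta^{-|T(x,S)\cap S'|}\Big]\le\gamma\,(1+\theta/\delta)^d\le\gamma\,e^{d\theta/\delta}.
\]
The right side of~\eqref{eq:planted} equals $\E[\mathbf 1_{x\oplus\xi\notin Z}\,f(x,\xi)]$, and $x\oplus\xi$ is uniform. By the Cauchy--Schwarz inequality,
\[
\gamma^2e^{-56d\sqrt\delta}\le\Pr[x\notin Z]\cdot\gamma\,e^{d\theta/\delta}.
\]
The theorem follows because $56\sqrt\delta+\theta/\delta=32\theta^{1/3}$.
\end{proof}

\subsection{Product measures}

We will apply the theorem both to biased bits and to whole blocks of bits. The following form covers both cases.

\begin{corollary}\label{cor:product}
Let $0<\theta\le1$. For $i\in[m]$, let $\nu_i$ be a probability measure on a finite subset $\Omega_i$ of a complex affine space. Let $(z_i,y_i,r_i)\in\Omega_i\times\Omega_i\times\{0,1\}$ be independent random triples with $z_i\sim\nu_i$ and
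\begin{equation}\label{eq:dom}
\Pr[z_i=a,\ y_i=a',\ r_i=1]\le\theta\,\nu_i(a)\nu_i(a')\qquad\text{for all }a,a'\in\Omega_i.
\end{equation}
Put $X_i=\{z_i,y_i\}$ if $r_i=1$, and $X_i=\{z_i\}$ otherwise. Then every polynomial $P$ of degree at most $d$ satisfies
\[
\Pr\Big[P\not\equiv0\text{ on }\prod_iX_i\Big]\le\exp\big(32\,d\,\theta^{1/3}\big)\Pr[P(z)\ne0].
\]
\end{corollary}

\begin{proof}
Suppose first that $z_i,y_i,r_i$ are independent, with $y_i\sim\nu_i$ and $\Pr[r_i=1]=\theta$. Sample independent points $a_i^0,a_i^1\sim\nu_i$ and a uniform $x\in\{0,1\}^m$, and take $z_i=a_i^{x_i}$ and $y_i=a_i^{1-x_i}$. Once the points $a_i^0,a_i^1$ are fixed, $P(z)$ is a polynomial of degree at most $d$ in $x$. Apply Theorem~\ref{thm:cube} to its zero set, with $S=\{i:r_i=1\}$, and average.

For the general case, start from these independent triples. When $(z_i,y_i,r_i)=(a,a',1)$, keep $r_i=1$ with probability equal to the ratio of the two sides of~\eqref{eq:dom}, and otherwise reset it to $0$. This only shrinks $X_i$, and it gives $(z_i,X_i)$ the prescribed law.
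\end{proof}

\section{The probabilistic degree of a single gate}\label{sec:or}

A polynomial of degree $d$ that vanishes on $d+1$ nonzero layers of the cube must vanish at the origin; this is a case of the Closure Builder Lemma of~\cite{Ven}. We need a version in which the polynomial may be nonzero on a small part of each scale. For $P(0)\ne0$, put
\[
a_j(P)=-\ln\mu_{2^{-j}}(\supp P)\ge0\qquad(j\ge1).
\]

\begin{theorem}[Sum over scales]\label{thm:scales}
There is an absolute constant $C_0$ such that $\sum_{j\ge1}a_j(P)\le C_0\deg P$ whenever $P(0)\ne0$.
\end{theorem}

\subsection{Splitting the degree between scales}

\begin{lemma}\label{lem:split}
Let $P(0)\ne0$, let $d=\deg P$, and let $c\ge1$ be an integer. There are random polynomials $P'$ and $P''$, both nonzero at the origin, with $\deg P'+\deg P''\le d$ and
\begin{align*}
a_{c+j}(P)&\le\E\,a_j(P') &&(j\ge1),\\
a_j(P)&\le\E\,a_j(P'')+32\,d\,2^{-(c-j)/3}&&(1\le j\le c).
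\end{align*}
\end{lemma}

\begin{proof}
Let $R$ be a $2^{-c}$-random set of variables. Obtain $P'$ from $P$ by setting the variables outside $R$ to zero. Choose a monomial of largest degree in $P'$. Let $P''$ be its coefficient when $P$ is viewed as a polynomial in the variables of $R$. Then $P''$ is a polynomial in the other variables, $P''(0)\ne0$, and $\deg P'+\deg P''\le d$.

We have $\mu_{2^{-c-j}}(\supp P)=\E\,\mu_{2^{-j}}(\supp P')$. The first inequality follows from the convexity of $-\ln$.

For the second, let $z\sim\mu_{2^{-j}}$ be independent of $R$. If $P''(z)\ne0$, then $P\not\equiv0$ on $\Cube(z,R)$. The triples $(z_i,1-z_i,\mathbf 1_{i\in R})$ satisfy~\eqref{eq:dom} with $\theta=2^{j-c}$, because each value of a bit has probability at least $2^{-j}$. Corollary~\ref{cor:product} gives
\[
\E\,\mu_{2^{-j}}(\supp P'')\le\exp\big(32\,d\,2^{-(c-j)/3}\big)\,\mu_{2^{-j}}(\supp P).
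\]
Take $-\ln$ and use convexity again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scales}]
Let $\Phi(m)$ be the least constant such that $\sum_{j\le m}a_j(P)\le\Phi(m)\deg P$ for all $P$ with $P(0)\ne0$, in any number of variables. For $p\le1/2$, a $p$-random set is a uniform subset of a $2p$-random set. So Fact~\ref{fact:basic}(b) gives $a_j(P)\le\deg P\cdot\ln2$. Thus $\Phi(m)$ is finite, and it is nondecreasing in $m$.

Let $t\ge4$ and $\ell=\lfloor\sqrt t\rfloor$. Fix $P$ of degree $d$, and put $A=\sum_{j\le3t}a_j(P)$. The integer interval $(t,2t]$ contains $\ell$ disjoint intervals of length $\ell$. One of them, say $(c-\ell,c]$, contributes at most $A/\ell$ to $A$. Apply Lemma~\ref{lem:split} to the indices $j\le c-\ell$ and to the indices in $(c,3t]$. Each range has at most $2t$ members, so
\[
\Big(1-\frac1\ell\Big)A\le\Phi(2t)\,\E[\deg P''+\deg P']+32d\sum_{i\ge\ell}2^{-i/3}
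\le\big(\Phi(2t)+160\cdot2^{-\ell/3}\big)d.
\]
Hence $\Phi(3t)\le(1-1/\ell)^{-1}\big(\Phi(2t)+160\cdot2^{-\ell/3}\big)$.

Use this along the sequence $t_0=4$, $t_{i+1}=\lfloor3t_i/2\rfloor$, noting that $\Phi(2t_{i+1})\le\Phi(3t_i)$. The corresponding $\ell_i\ge2$ grow geometrically. So $\prod_i(1-1/\ell_i)^{-1}$ and $\sum_i2^{-\ell_i/3}$ converge, and $\Phi$ is bounded.
\end{proof}

\subsection{Proof of the single-gate theorem}

\begin{proof}[Proof of Theorem~\ref{thm:or}]
The upper bound is Theorem~\ref{thm:known}(a). Let $\bP$ be an $\eps$-error probabilistic polynomial of degree $d$ for $\OR_n$. Let $\mathbf Q$ be $1-\bP$ conditioned on $\bP(0)=0$. Then $\mathbf Q(0)=1$. For $x\ne0$ we have $\Pr[\mathbf Q(x)\ne0]\le\eps/(1-\eps)\le\sqrt\eps$, as $\eps\le3/8$.

Suppose that $n\ge4k$, and put $h=\lfloor\log(n/(2k))\rfloor\ge\frac14\log(1+n/k)$. For $1\le j\le h$, the origin has $\mu_{2^{-j}}$-measure at most $e^{-2k}=\eps^2$. Therefore
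\[
\E\,\mu_{2^{-j}}(\supp\mathbf Q)\le\eps^2+\eps^{1/2}\le\eps^{1/4}.
\]
By convexity, $\E\,a_j(\mathbf Q)\ge k/4$. Theorem~\ref{thm:scales} gives $C_0d\ge hk/4$, as required.

Suppose that $n<4k$. Since $k\log(1+n/k)\le2n$, it suffices to show $d=\Omega(n)$. By Fact~\ref{fact:basic}(b),
\[
2^{-d}\le\E\,\mu_{1/2}(\supp\mathbf Q)\le2^{-n}+(1-2^{-n})\sqrt\eps .
\]
The right side is less than $1$ and at most $2\cdot2^{-n/8}$. So $d\ge1$ and $d\ge n/8-1$, whence $d\ge n/16$.
\end{proof}

\section{Lifting through two layers}\label{sec:lift}

We now construct the substitution called for at the end of Section~\ref{sec:prelim}. Keep the notation of Theorem~\ref{thm:lift}, and put
\[
b=\Big\lfloor\frac L4\Big\rfloor,\qquad J=\Big\lfloor\frac L{4\log\Gamma}\Big\rfloor,\qquad
p_j=\frac{\Gamma^{-j}}b\ \ (j\in[J]),\qquad \alpha=n^{-1/2},\qquad\theta=\frac L\Gamma .
\]
Then $N=bJ$ and $1\le J\le b$. The hypothesis $L\le\Gamma\le n^{1/4}$ also gives
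\begin{equation}\label{eq:params}
p_J\ge n^{-1/2},\qquad \frac{4b}\Gamma\le\theta\le1,\qquad J2^b\alpha\le bn^{-1/4}\le\theta .
\end{equation}

\subsection{Embedding a small cube in one block}

A \textsf{block} is a copy of $\Omega=\{0,1\}^n$. Label its bits independently. A bit receives each label $(j,t)\in[J]\times[b]$ with probability $p_j$, and otherwise remains unlabelled. This is possible since $\sum_j\Gamma^{-j}<1$. The labels define a random linear map
\[
\pi:\{0,1\}^{[J]\times[b]}\longrightarrow\Omega .
\]
In $\pi(w)$, a bit labelled $(j,t)$ has value $w_{j,t}$, and an unlabelled bit has value $0$. In particular, $\pi(0)=0$.

Regard $w$ as a matrix with $J$ rows. The \textsf{class} of $w\ne0$ is the pair $(j,v)$, where $j$ is the index of its first nonzero row and $v$ is that row. The set $\mathcal C$ of classes has size $J(2^b-1)$. All $w$ of class $(j,v)$ are mapped into one random subcube $C_{j,v}\subseteq\Omega$, defined as follows:
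\begin{itemize}
\item bits labelled $(j,t)$ with $v_t=1$ are equal to $1$;
\item bits labelled $(j',t)$ with $j'>j$ are free;
\item all other bits are equal to $0$.
\end{itemize}
The lowest vertex of $C_{j,v}$ has law $\mu_{|v|p_j}$. Let $\beta$ be the average of these laws over $(j,v)\in\mathcal C$. By~\eqref{eq:params},
\begin{equation}\label{eq:betazero}
\beta(\{0\})\le(1-p_J)^n\le e^{-\sqrt n}.
\end{equation}

Define a random set $X\subseteq\Omega$. With probability $\alpha$, it is $\{\pi(w):w\ne0\}$. Otherwise it is a single point with law $\beta$. The next proposition shows that, for vanishing of low-degree polynomials, $X$ behaves like a single point.

\begin{proposition}\label{prop:blocks}
Let $X_1,\ldots,X_m$ be independent copies of $X$, and let $P$ have degree at most $d$ on $\Omega^m$. Then
\[
\Pr\Big[P\not\equiv0\text{ on }\prod_iX_i\Big]\le\exp\big(64\,d\,\theta^{1/3}\big)\,\beta^{\otimes m}(\supp P).
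\]
\end{proposition}

The proof uses the following comparison, which lets us take the union bound over classes separately in each block.

\begin{lemma}\label{lem:hit}
Let $X,X'$ be random subsets of $\Omega$ such that $\Pr[X\cap A\ne\varnothing]\le\Pr[X'\cap A\ne\varnothing]$ for every $A\subseteq\Omega$. Then, for independent copies and every $W\subseteq\Omega^m$,
\[
\Pr\Big[W\cap\prod_iX_i\ne\varnothing\Big]\le\Pr\Big[W\cap\prod_iX_i'\ne\varnothing\Big].
\]
\end{lemma}

\begin{proof}
Replace the factors one at a time. When all other factors are fixed, the event says that the remaining factor meets a fixed subset of $\Omega$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:blocks}]
Put $\alpha'=|\mathcal C|\alpha$. By~\eqref{eq:params}, $\alpha'\le\theta\le1$.

\medskip\noindent\emph{Step 1: one class in each block.} Define $X'$ as follows. Start with a point $x\sim\beta$. Independently, with probability $\alpha'$, add the subcube $C_{j,v}$ of a uniformly random class.

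Fix $A\subseteq\Omega$. Let $h$ be the probability that $\{\pi(w):w\ne0\}$ meets $A$, and let $h'$ be the probability that the subcube of a uniformly random class meets $A$. The union bound gives $\alpha h\le\alpha'h'$. Hence
\[
\Pr[X\cap A\ne\varnothing]=(1-\alpha)\beta(A)+\alpha h\le\beta(A)+(1-\beta(A))\alpha h\le\Pr[X'\cap A\ne\varnothing].
\]
By Lemma~\ref{lem:hit}, we may replace every $X_i$ by an independent copy $X_i'$ of $X'$.

\medskip\noindent\emph{Step 2: from subcubes to their lowest vertices.} Condition on the points $x_i$, on the set $I$ of blocks that receive a subcube, and on the classes of these subcubes. The subcubes $C_i$, $i\in I$, remain random, with independent bits.

For $T\subseteq I$ and $y\in\Omega^I$, let $P_T(y)$ be the value of $P$ at the point that equals $y_i$ in the blocks $i\in T$ and $x_i$ in all other blocks. By Fact~\ref{fact:basic}(c), there is a polynomial $\widetilde P$ of degree at most $d$ on $\Omega^I$ with support $\bigcup_T\supp P_T$. Then $P\not\equiv0$ on $\prod_iX_i'$ if and only if $\widetilde P\not\equiv0$ on $\prod_{i\in I}C_i$.

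Consider one bit of a subcube of class $(j,v)$. Its value at the lowest vertex is $1$ with probability $p=|v|p_j\le1/2$. If the bit is free, that value is $0$. The probability that it is free is
\[
\sum_{j<j'\le J}\Gamma^{-j'}\le2\Gamma^{-j-1}=\frac{2b}\Gamma\,p_j\le\theta\,p(1-p).
\]
So~\eqref{eq:dom} holds for the triple formed by the value at the lowest vertex, the constant $1$, and the indicator that the bit is free. Apply Corollary~\ref{cor:product} to $\widetilde P$, with one coordinate for each bit. At the cost of a factor $\exp(32d\theta^{1/3})$, we may replace every $C_i$ by its lowest vertex $y_i$.

\medskip\noindent\emph{Step 3: from two points to one.} Remove the conditioning. The set in block $i$ is now $\{x_i,y_i\}$ with probability $\alpha'\le\theta$, and $\{x_i\}$ otherwise, where $x_i$ and $y_i$ are independent with law $\beta$. Apply Corollary~\ref{cor:product} to $P$, this time with one coordinate for each block. A second factor $\exp(32d\theta^{1/3})$ leaves only the point $x\sim\beta^{\otimes m}$.
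\end{proof}

\subsection{Proof of the lifting theorem}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Probabilistic degree does not change when input variables are negated. Negating the inputs of $G$ in the first case of the theorem, and those of $F$ in the second, we may assume that $G:\Omega^n\to\{0,1\}$ equals $1$ exactly when one of its $n$ blocks is $0$. An input to $F\circ G$ consists of $M$ groups of $n$ blocks. Let $\bP$ be an $\eps$-error probabilistic polynomial for $F\circ G$ of degree at most $d$.

Independently of $\bP$, define a random affine map $\Pi:(\{0,1\}^N)^M\to(\Omega^n)^M$. Each block is \emph{active} with probability $\alpha$. An active block in group $i$ is set to $\pi(w_i)$, using its own copy of $\pi$. An inactive block is set to a constant with law $\beta$. All these choices are independent. By Proposition~\ref{prop:reduce}, the random polynomial $(\bP\circ\Pi)^\flat$ has degree at most $d/N$. We bound its error at a fixed $u\in\{0,1\}^M$.

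Condition on $\bP$ and on all choices in the groups with $u_i=1$. On $\Pi(B_u)$ these groups are constant, and their active blocks are $0$. After substituting these constants, $\bP-F(u)$ is a polynomial of degree at most $d$ in the remaining blocks. In those blocks, $\Pi(B_u)$ is contained in a product of independent copies of $X$. Propositions~\ref{prop:reduce} and~\ref{prop:blocks} give, after averaging,
\[
\Pr\big[(\bP\circ\Pi)^\flat(u)\ne F(u)\big]\le\exp\big(64\,d\,\theta^{1/3}\big)\Pr[\bP(z)\ne F(u)].
\]
Here $z$ has the constants just described in the groups with $u_i=1$, and independent blocks of law $\beta$ in the groups with $u_i=0$. It is independent of $\bP$.

If $u_i=1$, then $G$ equals $1$ on group $i$ of $z$ whenever that group has an active block. This fails with probability $(1-\alpha)^n\le e^{-\sqrt n}$. If $u_i=0$, then $G$ equals $0$ on group $i$ except with probability at most $ne^{-\sqrt n}$, by~\eqref{eq:betazero}. So $(F\circ G)(z)=F(u)$ except with probability at most $Mne^{-\sqrt n}$. Therefore $\Pr[\bP(z)\ne F(u)]\le\eps+Mne^{-\sqrt n}$, which proves the theorem.
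\end{proof}

\section{Solving the approximation problem}\label{sec:solve}

It remains to iterate the lifting theorem. Put $F_1=\OR_n$, and
\[
F_{j+1}=\begin{cases}F_j\circ(\OR_n\circ\AND_n)&\text{if $j$ is odd},\\ F_j\circ(\AND_n\circ\OR_n)&\text{if $j$ is even}.\end{cases}
\]
After adjacent gates of the same type are merged, $F_D$ is a read-once formula of depth $D$ on $n^{2D-1}$ variables. Its bottom gates have fan-in $n$, and its other gates have fan-in $n^2$.

\begin{theorem}[An explicit hard formula]\label{thm:tree}
There is an absolute constant $c>0$ with the following property. Let $n\ge4$, $L=\log n$, and $1\le D\le L/(40\log L)$. If $\exp(-n^{1/4})\le\eps\le1/3$, then
\[
\pdeg_\eps(F_D)\ge c\,L\Big(\frac{L^2}{400\,D\log L}\Big)^{D-1}\ln\frac1\eps .
\]
\end{theorem}

\begin{proof}
The hypotheses force $L>300$. Put $k=\ln(1/\eps)$, so that $1\le k\le n^{1/4}$, and let $d=\pdeg_\eps(F_D)$. We may assume $d\le kL^{2D-1}$, since otherwise the bound holds with $c=1$.

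Take $\Gamma=L^{6D+4}$. Then $\log\Gamma\le10D\log L\le L/4$, so Theorem~\ref{thm:lift} applies, with
\[
N\ge\frac L5\cdot\frac{L}{80D\log L}=\frac{L^2}{400D\log L},\qquad 64\,d\,(L/\Gamma)^{1/3}\le\frac{64k}{L^2}.
\]
Apply it $D-1$ times, passing from $F_D$ down to $F_1$. At each step the degree is at most $d$, and $Mn\le n^{2D}$. We obtain a probabilistic polynomial for $\OR_n$ of degree at most $d/N^{D-1}$ and error at most
\[
\big(\eps+Dn^{2D}e^{-\sqrt n}\big)\exp\big(64Dk/L^2\big).
\]
Since $Dn^{2D}\le2^{L^2}$ and $L>300$, the first factor is at most $1.05\,\eps\le\eps\,e^{k/20}$. The second is at most $e^{k/20}$. So the error is at most $\eps^{9/10}\le3^{-9/10}<3/8$. Theorem~\ref{thm:or} now gives
\[
d/N^{D-1}=\Omega\big(k\log(1+n/k)\big)=\Omega(kL).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the lower bound, take $n=\lfloor(s/2)^{1/(2D-1)}\rfloor$. Then $F_D$ has size at most $2n^{2D-1}\le s$. For fixed $D$ and large $s$ we have $s^{1/(8D)}\le n^{1/4}$ and $D\le L/(40\log L)$. So Theorem~\ref{thm:tree} applies, with $L=\Theta_D(\log s)$.

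We recall the standard upper bound for completeness. By Theorem~\ref{thm:known}(a), a gate of fan-in at most $s$ has a $1/6$-error probabilistic polynomial of degree $O(\log s)$. By Theorem~\ref{thm:known}(b), the error of each of its inputs can be reduced from $1/3$ to $1/(6s)$ at the cost of a factor $O(\log s)$ in degree. Composing gives
\[
\pdeg_{1/3}(s,1)=O(\log s),\qquad \pdeg_{1/3}(s,j+1)\le O(\log^2s)\,\pdeg_{1/3}(s,j).
\]
One more application of Theorem~\ref{thm:known}(b) reduces the error to $\eps$.
\end{proof}

\section{Further remarks}\label{sec:remarks}

\paragraph*{Where characteristic zero is used.} Propositions~\ref{prop:reduce} and~\ref{prop:hilbert} hold over every field. Lemma~\ref{lem:det}, however, sees only the Hilbert function over $\C$. The conclusions fail over $\mathbb F_2$. There the zero set of $X_1+\cdots+X_n$ has density $1/2$ and contains no subcube of positive dimension. This violates the inequality of Theorem~\ref{thm:cube} when $\theta$ is small and $n$ is large.

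\paragraph*{Where the iterated logarithm is lost.} Step~2 of Proposition~\ref{prop:blocks} charges the full degree $d$ against the gap $\Gamma$ between consecutive scales. This forces $\Gamma$ to be a power of $\log n$, so only about $\log n/\log\log n$ scales fit in a block. Lemma~\ref{lem:split} avoids this loss at the output gate. We have not been able to avoid it in the other $D-1$ layers.

\paragraph*{Further directions.} We leave the following questions open.
\begin{itemize}
\item Is $\pdeg_{1/3}(s,D)=\Theta_D((\log s)^{2D-1})$ for $D\ge2$?
\item Can $\theta^{1/3}$ be replaced by $\theta^{1/2}$ in Theorem~\ref{thm:cube}?
\item How much independence is needed to fool circuits of depth $D$? Theorem~\ref{thm:main} concerns polynomials with small error at every input, and gives no lower bound for this question.
\end{itemize}

\end{document}
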